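\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\sa}{\mathsf A}
\newcommand{\sbb}{\mathsf B}
\newcommand{\scc}{\mathsf C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\capp}{cap}
\DeclareMathOperator{\cupp}{cup}

\title[Localization in the Lorentz mirror model]{Localization in the Lorentz mirror model\\ of density $8/9$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in the Lorentz mirror model of density $8/9$ on the square lattice, every light ray is almost surely periodic, and that a given ray reaches distance $R$ with probability of order $1/\log R$. The proof rests on a product formula, in terms of partition functions of the Brauer loop model, for the density of the infinite ray on a cylinder of odd circumference.
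\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A {\em mirror configuration} assigns to each vertex of $\Z^2$ one of the three ways of pairing its incident edges, which we name after the cardinal points:
\begin{center}
\begin{tabular}{clc}
state $\sa$: & S--E and W--N & (a mirror $\diagup$),\\
state $\sbb$: & S--W and E--N & (a mirror $\diagdown$),\\
state $\scc$: & S--N and W--E & (no mirror).
\end{tabular}
\end{center}
These pairings split the edges into {\em trajectories}, each of which is closed or doubly infinite. We choose the states independently, with probabilities $a$, $b$ and $c$. The case $a=b=p/2$ is the {\em Lorentz mirror model} of density $p$, introduced by Ruijgrok and Cohen \cite{RC}. We write $\gamma$ for the trajectory through the edge $\eps$ that joins $(0,0)$ to $(0,1)$, and $\theta(R)$ for the probability that $\gamma$ leaves the square $[-R,R]^2$.

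The main problem about this model is whether, for $p>0$, all trajectories are almost surely closed; see \cite[Section 13.3]{Gri}. At density $1$ the trajectories do not cross, and they are the boundaries of the clusters of critical bond percolation. This gives the following result \cite{Gri,BT}.

\begin{theo}
{\em (Grimmett; Bunimovich, Troubetzkoy).}
For $p=1$, almost surely all trajectories are closed.
\end{theo}

For $p<1$ the link with percolation is lost and, to our knowledge, the problem has not been decided for any density in $(0,1)$. A parity argument on a cylinder gives a lower bound \cite{KS}.

\begin{theo}\label{theo:KS}
{\em (Kozma, Sidoravicius).}
For every density, $\theta(R)\ge 1/(2R+1)$.
\end{theo}

On cylinders of even circumference, Li \cite{Li} bounded the extent of the trajectories by a power of the circumference. In the plane, simulations and field theory predict that the trajectories are closed, but that $\theta(R)$ decays only logarithmically \cite{ZKC,JRS,NSSO}. Our main result confirms this prediction at one density.

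\begin{theo}\label{theo:main}
For $p=8/9$, almost surely all trajectories are closed. More precisely, there are constants $C_1,C_2>0$ such that for all integers $R\ge2$,
\begin{equation}\label{eq:main}
\frac{C_1}{\log R}\le\theta(R)\le\frac{C_2}{\log R}.
\end{equation}
\end{theo}

The density $8/9$ is the symmetric point of a curve on which the model satisfies the Yang-Baxter equation \cite{MNR}. We obtain localization along this whole curve.

\begin{theo}\label{theo:curve}
Suppose that $a,b,c>0$ and
\begin{equation}\label{eq:curve}
ab=2c(a+b).
\end{equation}
Then almost surely all trajectories are closed, and the lower bound in \eqref{eq:main} holds.
\end{theo}

Our method comes from the study of alternating sign matrices (ASM's). By the Razumov-Stroganov correspondence \cite{RS,CS}, the link patterns of the model of density $1$ on a half-cylinder are distributed like those of ASM's. De Gier and Nienhuis \cite{dGN} discovered an analogue of this correspondence for the curve \eqref{eq:curve}, in which degrees of algebraic varieties replace numbers of ASM's. It was established by Di Francesco, Knutson and Zinn-Justin \cite{DFZJ,KZJ}. From their polynomials we build a partition function for the whole cylinder, and we show that it is the product of two known ones. For this we follow the scheme by which Aval and Duchon \cite{AD}, after Kuperberg \cite{Kup}, factored the partition function of quarter-turn symmetric ASM's: we bound a degree, prove symmetries, and compare specializations. A separate argument, valid for all $a,b,c>0$, then takes us from the cylinder to the plane.

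Section \ref{sec:cyl} states the product formula on the cylinder and its relation with the plane. Section \ref{sec:part} introduces the partition functions and states the identity behind the formula. The proofs are in Section \ref{sec:proofs}, and Section \ref{sec:open} lists what remains open.

\section{Mirrors on a cylinder of odd circumference}\label{sec:cyl}

In this section $a,b,c$ are arbitrary positive probabilities. We consider the same model on the cylinder $(\Z/L\Z)\times\Z$, with $L$ odd, and number the columns from $1$ to $L$.

Call a row {\em closing} if its states are $\sa,\sbb,\sa,\sbb,\dots,\sa,\sbb,\scc$. Such a row joins its lower edges in the pairs $(1,2),\dots,(L-2,L-1)$ and its upper edges in the pairs $(2,3),\dots,(L-1,1)$. It can be crossed only along column $L$.

\begin{lemm}
Almost surely there is exactly one infinite trajectory $\Gamma$ on the cylinder, and it goes from the lower end to the upper end.
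\end{lemm}

\begin{proof}
Almost surely there are infinitely many closing rows in both directions. The finite region between two consecutive closing rows has exactly two exits, so these exits are joined to each other. The resulting pieces form $\Gamma$. Any other trajectory stays in one region.
\end{proof}

\begin{defi}
We denote by $P_L$ the probability that a given vertical edge of the cylinder belongs to $\Gamma$.
\end{defi}

Define integers $B_0,B_1,B_2,\ldots=1,1,1,3,7,55,307,\dots$ by
\begin{equation}\label{eq:B}
B_{2n}=\det_{0\le i,j<n}\binom{2i+2j+1}{2i},\qquad
B_{2n+1}=\det_{0\le i,j<n}\binom{2i+2j+3}{2i+1}.
\end{equation}

\begin{theo}\label{theo:form}
If \eqref{eq:curve} holds, then for every odd $L$,
\begin{equation}\label{eq:form}
P_L=\frac{B_{L-1}\,B_{L+1}}{B_L^{\,2}}.
\end{equation}
\end{theo}

For instance $P_3=7/9$ and $P_5=2149/3025$. The closest earlier formulas concern density $1$. There, Mitra and Nienhuis \cite{MN} conjectured that $P_L=A(L)/A_{\textsc{HT}}(L)^2$, where $A$ and $A_{\textsc{HT}}$ count all ASM's and half-turn symmetric ones. Ikhlef and Ponsaing \cite{IP} obtained a formula of the same shape as \eqref{eq:form} for an edge on the boundary of a strip; see also Zhou \cite{Zhou}.

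An infinite trajectory of the plane need not correspond to $\Gamma$, since the cylinder also carries long closed trajectories. The next proposition shows that these change the count by a bounded factor only. Two vertices of $\Z^2$ are called {\em congruent modulo $L$} if they differ by a multiple of $(L,0)$.

\begin{prop}\label{prop:compare}
Let $a,b,c>0$, let $\lambda=\max(a,b,c)$, and let $L\ge3$ be odd.
\begin{enumerate}
\item[(i)] If $L\ge2R+1$, then $\theta(R)\ge P_L$.
\item[(ii)] In the plane, the probability that $\gamma$ is infinite, or contains two distinct vertices congruent modulo $L$, is at most $P_L/(1-\lambda)$.
\end{enumerate}
In particular, all trajectories of the plane are almost surely closed if and only if $\inf_LP_L=0$.
\end{prop}

Part (i) is the argument of \cite{KS}. It gives Theorem \ref{theo:KS}, because $\Gamma$ uses at least one of the $L$ vertical edges at each height.

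\section{Link patterns and partition functions}\label{sec:part}

\subsection{Notations}

We set
\[
a(u)=\frac{2(1-u)}{(1+u)(2-u)},\quad
b(u)=\frac{2u}{(1+u)(2-u)},\quad
c(u)=\frac{u(1-u)}{(1+u)(2-u)}.
\]
These three weights have sum $1$, and satisfy $b(u)=a(1-u)$ and $c(u)=c(1-u)$. As $u$ runs over $(0,1)$, they describe the curve \eqref{eq:curve}.

Let $L$ be odd. A {\em link pattern} of size $L$ is a partition of $\{1,\dots,L\}$ into pairs, called arcs, and one {\em free} point. Arcs may cross. Let $V_L$ be the vector space with the link patterns as a basis. For $1\le i<L$ we use the following maps:
\begin{itemize}
\item $f_i:V_L\to V_L$ exchanges the points $i$ and $i+1$;
\item $\capp_i:V_L\to V_{L-2}$ joins the points $i$ and $i+1$ and then erases them, together with the closed loop that may appear;
\item $\cupp_i:V_{L-2}\to V_L$ inserts an arc in positions $i$ and $i+1$;
\item $\rho:V_L\to V_L$ moves each point $j$ to $j+1$ modulo $L$.
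\end{itemize}
We put $e_i=\cupp_i\capp_i$ and
\[
\check R_i(u)=a(u)+b(u)\,e_i+c(u)\,f_i .
\]
We have $f_i^2=1$ and $e_i^2=e_if_i=f_ie_i=e_i$. On the three common eigenspaces of $e_i$ and $f_i$, the operator $\check R_i(u)$ acts as $1$, $\frac{1-u}{1+u}$ and $\frac{(1-u)(2+u)}{(1+u)(2-u)}$. Hence
\begin{equation}\label{eq:unit}
\check R_i(u)\check R_i(-u)=1 .
\end{equation}

Placing one row of the cylinder on top of a link pattern, and erasing closed loops, produces a new link pattern. The {\em transfer matrix} $T_L(t;z_1,\dots,z_L)$ is the weighted sum of these operations, where the states in column $j$ have weights $a(t-z_j)$, $b(t-z_j)$ and $c(t-z_j)$.

\begin{rema}\label{rema:markov}
If all the $t-z_j$ lie in $(0,1)$, then $T_L$ is the matrix of a Markov chain. A closing row sends all link patterns to the same one. Therefore the chain has a unique stationary law, converges to it from any initial pattern, and every vector fixed by $T_L$ is a multiple of that law.
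\end{rema}

The arcs of two link patterns $\alpha$ and $\beta$ together form some cycles and one path. The path joins the two free points, and is a single point if they coincide. We define a symmetric bilinear form on $V_L$ by
\[
\langle\alpha,\beta\rangle=\begin{cases}1&\text{if the point $1$ lies on this path,}\\ 0&\text{otherwise.}\end{cases}
\]

\subsection{Partition functions for the half-cylinder and the cylinder}

Apart from textbook facts, the following theorem is the only result that we use without proof.

\begin{theo}\label{theo:KZJ}
{\em (Di Francesco, Zinn-Justin; Knutson, Zinn-Justin).}
Let $L=2n+1$. There is a non-zero vector $\Psi_L(z_1,\dots,z_L)$ of $V_L$, whose entries are real polynomials of total degree at most $2n^2$, such that for $1\le i<L$,
\begin{align}
\check R_i(z_i-z_{i+1})\,\Psi_L(\dots,z_i,z_{i+1},\dots)&=\Psi_L(\dots,z_{i+1},z_i,\dots),\label{eq:exch}\\
\rho\,\Psi_L(z_2,\dots,z_L,z_1)&=\Psi_L(z_1,\dots,z_L).\label{eq:rot}
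\end{align}
\end{theo}

These vectors were introduced, in even size, in \cite{DFZJ}. They are constructed in all sizes in \cite{KZJ}, where their entries are identified with the multidegrees of the top-dimensional components of the Brauer loop scheme. The number $2n^2$ is the codimension of these components in the space of $L\times L$ matrices with zero diagonal. For $L=3$, the entry of the pattern with free point $i$ is $(1+z_{i-1}-z_i)(1+z_i-z_{i+1})$.

Let $g(x)=x/(1-x^2)$, and let $G$ be the antisymmetric matrix $(g(z_i-z_j))_{1\le i,j\le L}$. For $L$ of either parity we define
\begin{equation}\label{eq:Z}
Z_L(z_1,\dots,z_L)=\prod_{i<j}\frac1{g(z_i-z_j)}\times
\begin{cases}\Pf G&\text{if }L=2n,\\[2pt]
(-1)^n\Pf\begin{pmatrix}G&\mathbf 1\\-\mathbf 1^{\mathsf T}&0\end{pmatrix}&\text{if }L=2n+1,\end{cases}
\end{equation}
where $\mathbf 1$ is a column of ones. Thus $Z_0=Z_1=Z_2=1$. The next statement is also due to \cite{DFZJ,KZJ}; we shall deduce it from Theorem \ref{theo:KZJ} in our conventions.

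\begin{prop}\label{prop:sum}
For odd $L$, the vector $\Psi_L(z_1,\dots,z_L)$ is fixed by $T_L(t;z_1,\dots,z_L)$, and the sum of its entries is a non-zero constant multiple of $Z_L$.
\end{prop}

We normalize $\Psi_L$ so that this sum equals $Z_L$. The partition function of the cylinder with a marked edge on $\Gamma$ is
\[
Y_L(z_1,\dots,z_L)=\bigl\langle\Psi_L(z_1,\dots,z_L),\,\Psi_L(-z_1,\dots,-z_L)\bigr\rangle .
\]

\begin{theo}\label{theo:factor}
For every odd $L$,
\begin{equation}\label{eq:factor}
Y_L(z_1,\dots,z_L)=Z_{L+1}(z_1,z_1,z_2,\dots,z_L)\;Z_{L-1}(z_2,\dots,z_L).
\end{equation}
\end{theo}

For $L=3$ and $(z_1,z_2,z_3)=(0,x,y)$, both sides are $7-3x^2-3y^2+2xy+x^2y^2$. Theorem \ref{theo:form} is obtained by setting all variables to $0$ in \eqref{eq:factor} and using the following values.

\begin{prop}\label{prop:hom}
For all $L\ge0$ we have $|Z_L(\mathbf 0)|=B_L>0$. If \eqref{eq:curve} holds and $L$ is odd, then $P_L=Y_L(\mathbf 0)/Z_L(\mathbf 0)^2$.
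\end{prop}

\section{Proofs}\label{sec:proofs}

Sections \ref{sub:sum} to \ref{sub:spec} prove Theorem \ref{theo:factor}. Section \ref{sub:hom} evaluates and estimates $P_L$. Section \ref{sub:plane}, which is independent of the previous ones, relates the cylinder to the plane.

\subsection{Transfer matrix and sum rule}\label{sub:sum}

We write
\[
\kappa_y(x)=(2+y-x)(1-y+x).
\]
A symmetric polynomial satisfies the {\em wheel condition} if it vanishes whenever three of its variables take values of the form $y-1$, $y$, $y+1$.

\begin{lemm}\label{lemm:Z}
The function $Z_L$ is a symmetric polynomial of total degree $\binom L2-\lfloor L/2\rfloor$. Its degree in each variable is at most $L-2$ for even $L$, and at most $L-1$ for odd $L$. It satisfies the wheel condition and the recurrence
\begin{equation}\label{eq:recZ}
Z_L(y,y+1,z_3,\dots,z_L)=Z_{L-2}(z_3,\dots,z_L)\prod_{k\ge3}\kappa_y(z_k).
\end{equation}
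\end{lemm}

\begin{proof}
The Pfaffian in \eqref{eq:Z}, multiplied by $\prod_{i<j}(1-(z_i-z_j)^2)$, is an antisymmetric polynomial. So $Z_L$ is a symmetric polynomial. Expanding the Pfaffian writes $Z_L$ as a signed sum, over the maximal matchings of $\{1,\dots,L\}$, of the product of $1/g(z_i-z_j)$ over the pairs $i<j$ that are not matched together. Each factor is a rational function of degree $1$, which gives the upper bounds on the degrees.

At $(z_1,z_2)=(y,y+1)$, only the matchings that contain $\{1,2\}$ contribute. Since $g(y-x)\,g(y+1-x)=-1/\kappa_y(x)$, we get \eqref{eq:recZ}. This recurrence implies the wheel condition. It also shows, by induction, that the bound on the total degree is attained.
\end{proof}

\begin{lemm}\label{lemm:wheel}
For $L\ge3$, the vector $\Psi_L$ vanishes when three cyclically consecutive variables are equal to $y-1$, $y$, $y+1$, in this order.
\end{lemm}

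\begin{proof}
We have $\check R_i(1)=e_i$. By \eqref{eq:exch}, when $z_{i+1}=z_i+1$ the vector $\Psi_L$ is supported by the patterns that contain the arc $(i,i+1)$. No pattern contains both $(1,2)$ and $(2,3)$, and the other positions follow from \eqref{eq:rot}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sum}]
For $t=z_1$ the first vertex of the row is forced into state $\sa$, and for $t=z_L+1$ the last one is forced into state $\sbb$. Reading the other vertices one after the other, we get
\begin{align*}
T_L(z_1;z_1,\dots,z_L)&=\rho\,\check R_{L-1}(z_1-z_L)\cdots\check R_1(z_1-z_2),\\
T_L(z_L+1;z_1,\dots,z_L)&=\rho^{-1}\check R_1(z_1-z_L)\cdots\check R_{L-1}(z_{L-1}-z_L).
\end{align*}
Both operators fix $\Psi_L$, by \eqref{eq:exch} and \eqref{eq:rot}. By rotation, $(T_L-1)\Psi_L$ vanishes at the $2L$ points $t=z_j$ and $t=z_j+1$. It also vanishes at $t=\infty$, where all states are $\scc$. For generic $z_j$ it is a rational function of $t$ with a denominator of degree $2L$, so it is zero.

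The operators $\check R_i$ preserve the sum of the entries of a vector. Hence the sum of the entries of $\Psi_L$ is symmetric. It satisfies the wheel condition by Lemma \ref{lemm:wheel}, and it is not zero by Remark \ref{rema:markov}. It remains to prove the following claim, for $L=2n+1$: every symmetric polynomial $S$ in $L$ variables, of total degree at most $2n^2$, that satisfies the wheel condition is a constant multiple of $Z_L$.

This is clear for $n=0$. For $n\ge1$, the wheel condition gives
\[
S(y,y+1,z_3,\dots,z_L)=Q(y,z_3,\dots,z_L)\prod_{k\ge3}\kappa_y(z_k),
\]
where $Q$ has total degree at most $2n^2-2(L-2)=2(n-1)^2$. By induction, the coefficient of each power of $y$ in $Q$ is a constant multiple of $Z_{L-2}$. As $Z_{L-2}$ has degree exactly $2(n-1)^2$, we get $Q=\mu Z_{L-2}$ for a constant $\mu$. Then $S-\mu Z_L$ is divisible by $\prod_{i\ne j}(1+z_i-z_j)$, whose degree exceeds $2n^2$. So $S=\mu Z_L$.
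\end{proof}

\subsection{Degrees}

The next lemma gains two units on the degree that one would expect from the definition of $Y_L$.

\begin{lemm}\label{lemm:degree}
For odd $L\ge3$, the degree of $Y_L$ in $z_L$ is at most $2L-4$.
\end{lemm}

\begin{proof}
Write $x=z_L$ and $\Psi_L=x^d\,\Phi+x^{d-1}\Phi'+\cdots$, where $\Phi$ and $\Phi'$ depend on $z_1,\dots,z_{L-1}$, and $\Phi$ is not identically zero. We shall prove polynomial identities in these variables, so we may suppose that they lie in $(-\frac12,\frac12)$. We take $t=\frac12$.

Let $T^\sa$, $T^\sbb$, $T^\scc$ be the transfer matrices in which the state of column $L$ is prescribed and has weight $1$. Expanding the weights of that column gives
\[
T_L=T^\scc+\frac2x\,(T^\sbb-T^\sa)+O(x^{-2}),\qquad x\to\infty .
\]
From $T_L\Psi_L=\Psi_L$ we deduce
\begin{equation}\label{eq:expand}
T^\scc\Phi=\Phi,\qquad \Phi'=T^\scc\Phi'+2\,(T^\sbb-T^\sa)\Phi .
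\end{equation}
Let $U\subset V_L$ be spanned by the patterns whose free point is $L$. This subspace is stable under $T^\scc$, and Remark \ref{rema:markov} applies to $T^\scc$ because a closing row has state $\scc$ in column $L$. So the stationary law of $T^\scc$ lies in $U$, and $\Phi$ is a multiple of it. In particular the sum of the entries of $\Phi$ is not identically zero, and Lemma \ref{lemm:Z} gives $d\le L-1$.

For two patterns of $U$, the path is the single point $L$. Thus the bilinear form vanishes on $U\times U$. We claim that also $\langle\Phi',\beta\rangle=0$ for every pattern $\beta\in U$. Iterating \eqref{eq:expand} gives
\[
\langle\Phi',\beta\rangle=\bigl\langle(T^\scc)^k\Phi',\beta\bigr\rangle+2\sum_{j=0}^{k-1}\bigl\langle(T^\scc)^j(T^\sbb-T^\sa)\Phi,\beta\bigr\rangle .
\]
The first term tends to $0$, since $(T^\scc)^k\Phi'$ converges to a vector of $U$. For the other terms, stack a pattern $\alpha\in U$, then $j+1$ rows with state $\scc$ in column $L$, then $\beta$. The open path of this picture is column $L$. At the lowest vertex of this column, the two horizontal edges belong to a closed loop. Putting either mirror at that vertex inserts the whole loop into the open path. So the open path has the same set of edges for the states $\sa$ and $\sbb$, and each term of the sum is zero. This proves the claim.

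The same facts hold for the opposite values of $z_1,\dots,z_{L-1}$. Hence the coefficients of $x^{2d}$ and $x^{2d-1}$ in $Y_L$ vanish, and its degree is at most $2d-2\le2L-4$.
\end{proof}

\subsection{Symmetries}

If $2\le i<L$, the maps $f_i$, $\capp_i$ and $\cupp_i$ do not involve the point $1$. Therefore
\begin{equation}\label{eq:adj}
\langle f_i\alpha,\beta\rangle=\langle\alpha,f_i\beta\rangle,\qquad
\langle\cupp_i\alpha',\beta\rangle=\langle\alpha',\capp_i\beta\rangle
\end{equation}
for $\alpha,\beta\in V_L$ and $\alpha'\in V_{L-2}$: in each equality, the two sides describe the same picture.

\begin{lemm}\label{lemm:sym}
The polynomial $Y_L$ is symmetric in $z_2,\dots,z_L$.
\end{lemm}

\begin{proof}
Let $2\le i<L$ and $u=z_i-z_{i+1}$. By \eqref{eq:exch}, exchanging $z_i$ and $z_{i+1}$ applies $\check R_i(u)$ to the first vector in the definition of $Y_L$, and $\check R_i(-u)$ to the second. These operators are self-adjoint by \eqref{eq:adj}, and inverse to each other by \eqref{eq:unit}.
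\end{proof}

\subsection{Specializations, recurrences}\label{sub:spec}

The first recurrence goes back to \cite{DFZJ}.

\begin{lemm}\label{lemm:specPsi}
{\em [specialization of $\Psi$]}
Let $L\ge3$ be odd, and let $z'$ be the list of the variables other than $z_i$ and $z_{i+1}$. With the specialized values in positions $i$ and $i+1$, we have
\begin{align}
\capp_i\Psi_L(\dots,y+1,y,\dots)&=\Bigl(\prod_{k\ne i,i+1}\kappa_y(z_k)\Bigr)\,\Psi_{L-2}(z'),\label{eq:cap}\\
\Psi_L(\dots,y,y+1,\dots)&=\Bigl(\prod_{k\ne i,i+1}\kappa_y(z_k)\Bigr)\cupp_i\Psi_{L-2}(z').\label{eq:cup}
\end{align}
\end{lemm}

\begin{proof}
Take $(z_i,z_{i+1})=(y+1,y)$ and $u=t-y$. Consider the vertices of columns $i$ and $i+1$ in a row, with their upper edges joined. Four ends remain: left, right, lower left and lower right. The pairing that joins the left end to the right end has total weight
\[
a(u-1)\,b(u)+c(u-1)\,c(u)=1 .
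\]
The pairing that joins the left end to the lower right end has total weight
\[
a(u-1)\,c(u)+c(u-1)\,b(u)=0 .
\]
The weights add up to $1$, so the third pairing has weight $0$ too. This shows that $\capp_iT_L=T_{L-2}(t;z')\capp_i$.

Consequently both sides of \eqref{eq:cap} are fixed by $T_{L-2}(t;z')$. Their entries have the same sum, by \eqref{eq:recZ}. By Remark \ref{rema:markov} they coincide for $z'$ near $0$, hence everywhere. Finally, \eqref{eq:cup} follows from \eqref{eq:cap} and \eqref{eq:exch}, since $\check R_i(1)=\cupp_i\capp_i$.
\end{proof}

\begin{lemm}\label{lemm:specY}
{\em [specialization of $Y$]}
For odd $L\ge3$,
\begin{equation}\label{eq:recY}
Y_L(z_1,y,y+1,z_4,\dots,z_L)=Y_{L-2}(z_1,z_4,\dots,z_L)\prod_{k\ne2,3}\kappa_y(z_k)^2 .
\end{equation}
Moreover $Y_L=0$ when $z_2=z_1+1$ and $z_L=z_1-1$.
\end{lemm}

\begin{proof}
Apply \eqref{eq:cup} to the first vector in the definition of $Y_L$, and use \eqref{eq:adj} to move $\cupp_2$ to the other side. The second vector has the values $-y$ and $-y-1$ in positions $2$ and $3$, so \eqref{eq:cap} applies to it. As $\kappa_{-y-1}(-x)=\kappa_y(x)$, we get \eqref{eq:recY}. The last assertion follows from Lemma \ref{lemm:wheel}.
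\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:factor}]
Both sides are $1$ for $L=1$. Let $L\ge3$, suppose the theorem known in size $L-2$, and let $D$ be the difference of the two sides in size $L$. By Lemmas \ref{lemm:Z}, \ref{lemm:degree} and \ref{lemm:sym}, the polynomial $D$ is symmetric in $z_2,\dots,z_L$, and has degree at most $2L-4$ in each of them.

By \eqref{eq:recZ}, the right-hand side of \eqref{eq:factor} also satisfies the recurrence \eqref{eq:recY}. So $D$ vanishes for $z_3=z_2+1$, and by symmetry
\[
D=F\cdot\prod_{2\le i<j\le L}\bigl(1-(z_i-z_j)^2\bigr)
\]
for some polynomial $F$. The product already has degree $2L-4$ in each of $z_2,\dots,z_L$. Hence $F$ depends only on $z_1$.

Now take $z_2=z_1+1$ and $z_L=z_1-1$, the other variables being generic. The product is then non-zero. But $Y_L$ vanishes by Lemma \ref{lemm:specY}, and $Z_{L+1}(z_1,z_1,z_2,\dots,z_L)$ vanishes by the wheel condition. Thus $F=0$.
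\end{proof}

\subsection{Homogeneous limit}\label{sub:hom}

We introduce the Hankel determinants
\[
H_n=\det_{0\le i,j<n}\bigl((2i+2j+1)!\bigr),\qquad H'_n=\det_{0\le i,j<n}\bigl((2i+2j+3)!\bigr).
\]
They are Gram determinants of monomials for the norm
\[
\|f\|^2=\int_0^\infty f(x)^2\,xe^{-x}\,dx,
\]
so they are positive. Taking the factorials out of the rows and columns of \eqref{eq:B} gives
\begin{equation}\label{eq:BH}
B_{2n}=H_n\Big/\prod_{k=0}^{2n-1}k!\,,\qquad B_{2n+1}=H'_n\Big/\prod_{k=0}^{2n}k!\,.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:hom}]
We have $g(x-y)=\sum_{r,s\ge0}g_{rs}x^ry^s$, where $g_{rs}=(-1)^s\binom{r+s}{r}$ if $r+s$ is odd, and $g_{rs}=0$ otherwise. For $L=2n$, the minor summation formula expresses $\Pf G$ as the sum, over the sets $I$ of $L$ non-negative integers, of $\Pf(g_{rs})_{r,s\in I}\,\det(z_i^r)_{i\le L,\,r\in I}$. After division by the Vandermonde product, only $I=\{0,\dots,L-1\}$ contributes at $\mathbf 0$. Hence $Z_{2n}(\mathbf 0)=\pm\Pf(g_{rs})_{0\le r,s<2n}$. For $L=2n+1$, the border of ones is paired with the exponent $0$, and in the same way $Z_{2n+1}(\mathbf 0)=\pm\Pf(g_{rs})_{1\le r,s\le2n}$. Separating even and odd indices turns these Pfaffians, up to sign, into the determinants \eqref{eq:B}. These are positive by \eqref{eq:BH}.

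Now let $(a,b,c)=(a(u),b(u),c(u))$, and cut the cylinder across the $L$ vertical edges at some height. The two halves define independent link patterns $\alpha$ and $\beta$, and the first edge belongs to $\Gamma$ if and only if $\langle\alpha,\beta\rangle=1$. The law of the lower pattern is fixed by $T_L(u;\mathbf 0)$. A reflection in a horizontal line exchanges $\sa$ and $\sbb$, so the law of the upper pattern is fixed by $T_L(1-u;\mathbf 0)$. By Remark \ref{rema:markov} and Proposition \ref{prop:sum}, both laws are $\Psi_L(\mathbf 0)/Z_L(\mathbf 0)$.
\end{proof}

Since $P_L\ge0$, Theorem \ref{theo:form} is now proved. We turn to the size of $P_L$, and write $h_N=1+\frac12+\dots+\frac1N$. The proof below uses polynomial inequalities for an exponential weight, of a classical type \cite{NT}, which we establish directly.

\begin{lemm}\label{lemm:asym}
If \eqref{eq:curve} holds, then for every $N\ge1$,
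\begin{equation}\label{eq:asym}
\frac{h_N^2}{4\pi^2}\le\sum_{n=0}^{N-1}\frac1{(2n+1)\,P_{2n+1}}\le32e^2\,h_{2N}^2 .
\end{equation}
\end{lemm}

\begin{proof}
Let $q_0,q_1,\dots$ be the polynomials, of degrees $0,1,\dots$, such that the $q_n(x^2)$ are orthonormal for $\|\cdot\|$. The determinant formula for orthogonal polynomials gives $q_n(0)^2={H'_n}^2/(H_nH_{n+1})$. By \eqref{eq:form} and \eqref{eq:BH}, this equals $1/((2n+1)P_{2n+1})$. So the sum in \eqref{eq:asym} is $K_N(0)$, where for real $y$
\[
K_N(y)=\sum_{n<N}q_n(y)^2=\max_{Q}\frac{Q(y)^2}{\|Q(x^2)\|^2},
\]
the maximum being over non-zero real polynomials $Q$ of degree less than $N$.

{\em Lower bound.} Let $E_j(x)=\prod_{k=1}^j\bigl(1+\frac{ix}{2\pi k}\bigr)$. For $x>0$ we have $|E_j(x)|^2\le\frac{\sinh(x/2)}{x/2}\le e^{x/2}$. Put $x_0=2\pi/h_N$, and for real $x$ define
\[
s(x)=\frac{x_0}{x}\,\operatorname{Im}E_N(x)=\frac1{h_N}\sum_{j=1}^N\frac{\operatorname{Re}E_{j-1}(x)}{j}.
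\]
The second equality comes from $E_j-E_{j-1}=\frac{ix}{2\pi j}E_{j-1}$. Thus $s$ is an even polynomial of degree less than $N$, with $s(0)=1$, and $|s(x)|\le e^{x/4}\min(1,x_0/x)$ for $x>0$. We take $Q(x^2)=s(x)^2$. Then $Q(0)=1$ and
\[
\|Q(x^2)\|^2\le\int_0^\infty\min(1,x_0/x)^4\,x\,dx=x_0^2 .
\]
Hence $K_N(0)\ge x_0^{-2}$.

{\em Upper bound.} Let $M=2N$, and let $f(x)=Q(x^2)$ have norm $1$ and degree at most $M-2$. Set $E(x)=\prod_{k=1}^M(1-4ix/k)$. For $0\le x\le M$, the factors with $k\le x$ give $|E(x)|^2\ge e^{x-1}$.

For $x\ge M$ we expand $f$ in the Laguerre polynomials
\[
\frac1{\sqrt{k+1}}\sum_{j=0}^k\binom{k+1}{j+1}\frac{(-x)^j}{j!},\qquad 0\le k\le M-2,
\]
which are orthonormal for $\|\cdot\|$. The coefficients of $f$ have modulus at most $1$, so $|f(x)|\le2^Mx^{M-2}/(M-2)!$. Since $|E(x)|\ge(4x)^M/M!$, we get $|f(x)/E(x)|\le2^{-M}M^2x^{-2}$.

The two ranges together show that the function $J(x)=xf(x)^2/E(x)^2$ satisfies
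\[
\int_{-\infty}^\infty|J(x)|\,dx\le2\Bigl(e+\frac{M^2}{2\cdot4^{M}}\Bigr)<8 .
\]
This function has no pole in the closed upper half-plane, and is $O(|x|^{-3})$ at infinity. By Cauchy's formula, $|J(i\eta)|\le2/\eta$ for $\eta>0$. We choose $\eta=1/(4h_M)$, so that $1\le E(i\eta)\le e$, and obtain $Q(-\eta^2)^2\le2e^2/\eta^2$. Therefore $K_N(-\eta^2)\le32e^2h_M^2$. Finally, the zeros of the $q_n$ are positive, so $K_N(0)\le K_N(-\eta^2)$.
\end{proof}

As $\sum_{n<N}1/(2n+1)\le h_N$, the lower bound in \eqref{eq:asym} implies
\begin{equation}\label{eq:min}
\min\{P_L:\ L\text{ odd},\ L<2N\}\le\frac{4\pi^2}{h_N}.
\end{equation}

\subsection{From the cylinder to the plane}\label{sub:plane}

Here $a,b,c$ are arbitrary positive probabilities, and $\lambda=\max(a,b,c)$. We say that a trajectory on the cylinder {\em wraps} if its edges contain a closed walk with non-zero winding number around the cylinder. The trajectory itself may have winding number $0$.

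A closed trajectory that wraps must meet $\Gamma$, and can be merged with it by changing one vertex. The difficulty is that $\Gamma$ has many self-intersections, so that the changed vertex cannot in general be recovered. We choose it on the loop-erasure of $\Gamma$, in the sense of Lawler \cite{Law}. With this choice it can always be recovered.

\begin{lemm}\label{lemm:merge}
Let $L\ge3$ be odd. On the cylinder, the probability that the trajectory $\gamma$ through $\eps$ is closed and wraps is at most $\frac{\lambda}{1-\lambda}P_L$.
\end{lemm}

\begin{proof}
Fix $M\ge1$. Orient $\Gamma$ upwards, and let $\Gamma(0),\Gamma(1),\dots$ be its successive vertices, starting from its first visit to the row $-M$. We put $s_0=0$, and for $i\ge0$
\[
\ell_i=\Gamma(s_i),\qquad t_i=\max\{t:\ \Gamma(t)=\ell_i\},\qquad s_{i+1}=t_i+1 .
\]
The loop-erasure $(\ell_i)_{i\ge0}$ is a simple path from the row $-M$ to the upper end of the cylinder. We call the part of $\Gamma$ between the times $s_i$ and $t_i$ the {\em loop erased at} $\ell_i$. For a vertex $v$, consider two events:
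\begin{itemize}
\item $\mathcal E_v$: the trajectory $\gamma$ is closed, it lies strictly above the row $-M$, and the first of the vertices $\ell_0,\ell_1,\dots$ that belongs to $\gamma$ is $v$;
\item $\mathcal F_v$: the vertex $v$ is one of the $\ell_i$, and $\eps$ belongs to the loop erased at $v$.
\end{itemize}
A trajectory uses each edge at most once. So the events $\mathcal F_v$ are disjoint, and they are all contained in the event $\eps\in\Gamma$.

Suppose that $\mathcal E_v$ holds, with $v=\ell_i$. Each of $\Gamma$ and $\gamma$ uses two of the four edges at $v$, so $s_i=t_i$. Give $v$ either of the two other states. The new infinite trajectory follows $\Gamma$ up to the time $s_i$, goes once around $\gamma$ in one direction or the other, and then follows the rest of $\Gamma$. Its first visit to the row $-M$ is unchanged. Since $\gamma$ avoids $\ell_0,\dots,\ell_{i-1}$, the times $t_0,\dots,t_{i-1}$ are unchanged too. Hence the vertex of index $i$ in the new loop-erasure is still $v$, and the loop erased at $v$ is $\gamma$. The new configuration therefore belongs to $\mathcal F_v$.

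Now condition on the states of all vertices other than $v$. We have shown that if one state of $v$ realizes $\mathcal E_v$, then both other states realize $\mathcal F_v$, and hence not $\mathcal E_v$. It follows that $\Prob(\mathcal E_v)\le\frac\lambda{1-\lambda}\Prob(\mathcal F_v)$, and
\[
\sum_v\Prob(\mathcal E_v)\le\frac{\lambda}{1-\lambda}\,P_L .
\]
If $\gamma$ is closed, wraps, and lies strictly above the row $-M$, then it separates this row from the upper end. It then shares a vertex with the loop-erasure, so one of the events $\mathcal E_v$ holds. We conclude by letting $M$ tend to infinity.
\end{proof}

Let now $L\ge3$ have either parity. We view a configuration on the cylinder as a periodic configuration of the plane. In any configuration of the plane, let $v_0=(0,0)$, $v_1=(0,1)$, $v_2,\dots$ be the vertices met by the light ray that starts along $\eps$. If $\gamma$ is closed, the ray repeats it periodically; otherwise the ray is unbounded. Let $\tau_L\le\infty$ be the first $k$ such that $v_k$ is congruent modulo $L$, but not equal, to an earlier $v_j$.

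\begin{lemm}\label{lemm:stop}
The ray stopped at time $\tau_L$ has the same law in the model on the plane and in the model on the cylinder of circumference $L$.
\end{lemm}

\begin{proof}
Take a path $v_0,\dots,v_k$ such that $v_0,\dots,v_{k-1}$ contain no two distinct congruent vertices. Requiring the ray to begin with this path is either impossible in both models, or prescribes the states of $v_1,\dots,v_{k-1}$. The states of the distinct vertices in this list are independent in both models, so the probabilities are equal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare}]
For (i), couple the two models so that they agree on $[-R,R]^2$. If $\gamma$ stays in this square in the plane, then it is also a closed trajectory of the cylinder.

The event in (ii) says that $\tau_L<\infty$, or that $\tau_L=\infty$ and the ray is unbounded. By Lemma \ref{lemm:stop} we may compute its probability on the cylinder. There, $\gamma$ wraps in the first case, and has infinitely many vertices in the second. So either $\gamma=\Gamma$, or $\gamma$ is closed and wraps. By Lemma \ref{lemm:merge}, the probability is at most $P_L+\frac\lambda{1-\lambda}P_L=P_L/(1-\lambda)$.

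By (i) and (ii), the trajectory $\gamma$ is almost surely closed if and only if $\inf_LP_L=0$. The model is invariant under translations and under the reflection in the main diagonal, and these act transitively on the countable set of edges. The last assertion follows.
\end{proof}

\subsection{Special value of the density; conclusion}

\begin{proof}[Proof of Theorem \ref{theo:curve}]
By \eqref{eq:min} we have $\inf_LP_L=0$. So all trajectories are almost surely closed, by Proposition \ref{prop:compare}. Next, $P_{2n+1}\le\theta(R)$ for $n\ge R$. The upper bound of Lemma \ref{lemm:asym}, with $N=R^2$, then gives
\[
32e^2\,h_{2R^2}^2\ge\frac1{\theta(R)}\sum_{n=R}^{R^2-1}\frac1{2n+1}\ge\frac{\log R}{3\,\theta(R)} .
\]
This is the lower bound in \eqref{eq:main}.
\end{proof}

From now on $(a,b,c)=(\frac49,\frac49,\frac19)$, so that the model is invariant under all symmetries of the square lattice. Only the upper bound in \eqref{eq:main} remains to be proved. For this we must rule out closed trajectories that are very long, but too thin to contain congruent vertices. A polynomial bound of the following kind is due to Li \cite{Li}; we include a proof of the form that we need.

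\begin{lemm}\label{lemm:even}
There is a constant $C$ such that, on the cylinder of circumference $2L\ge4$, a given band of $h$ consecutive rows is crossed from bottom to top by some trajectory with probability at most $CL^{12}/h$.
\end{lemm}

\begin{proof}
Let $m=2L+1$. We know that $\theta(L)\ge1/m$. A trajectory that goes from the origin to the outside of $[-L,L]^2$ crosses, in the short direction, one of the four rectangles obtained by rotating $\{1,\dots,L\}\times\{-L,\dots,L\}$. So this rectangle is crossed from left to right with probability at least $1/(4m)$. For some choice of the entrance and exit edges, the probability of such a crossing is at least $1/(4m^3)$.

A {\em block} of $m$ rows of the cylinder consists of two such rectangles. We ask for this crossing in the first one, and for its mirror image in the second. By independence, with probability at least $1/(16m^6)$ the block contains a closed trajectory $\zeta$ that winds once around the cylinder.

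Pile up blocks, and let $X_j$ be the number of pieces of trajectories that cross the band formed by the first $j$ blocks. The numbers $X_j$ are even and non-increasing, with $X_0=2L$. Condition on the first $j$ blocks, and suppose that $X_j>0$. Consider a configuration of the next block that contains a trajectory $\zeta$ as above, and for which $X_{j+1}=X_j$. Choose two crossings of the first $j+1$ blocks. They meet $\zeta$ at two distinct vertices. By changing the first vertex we insert $\zeta$ into the first crossing. By changing the second we then join the lower parts of the two crossings. After these changes, $X_{j+1}=X_j-2$.

Thus every configuration of the block that contains such a $\zeta$ differs in at most two vertices from one for which $X_{j+1}<X_j$. Changing two vertices multiplies the probability of a configuration by at least $1/16$. At most $3m^4$ configurations differ from a given one in at most two vertices. So the conditional probability that $X_{j+1}<X_j$ is at least $1/(768\,m^{10})$.

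After at most $L$ decreases we have $X_j=0$. The expected number of rows needed for this is at most $768\,Lm^{11}$, and the lemma follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
The weights satisfy \eqref{eq:curve}, so Theorem \ref{theo:curve} applies. It is enough to prove the upper bound for large $R$. Let $N=\lfloor R^{1/14}\rfloor$. By \eqref{eq:min} there is an odd $L<2N$ with $P_L\le4\pi^2/h_N$. Since $P_1=1$, we have $L\ge3$.

By Proposition \ref{prop:compare}, outside an event of probability at most $\frac95P_L$, the trajectory $\gamma$ is closed and $\tau_L=\infty$. In that case $\gamma$ has at most $L$ vertices in each row. If moreover it leaves $[-R,R]^2$, then it has more than $R$ vertices, and meets more than $R/L$ rows. It therefore crosses one of the two bands of $h=\lfloor R/(2L)\rfloor-1$ rows that lie just above and just below the row $0$.

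Now $\tau_L=\infty$ implies $\tau_{2L}=\infty$. By Lemma \ref{lemm:stop}, we may bound the probability of this last situation on the cylinder of circumference $2L$. Lemma \ref{lemm:even} gives
\[
\theta(R)\le\frac95\cdot\frac{4\pi^2}{h_N}+\frac{2CL^{12}}{h}
=O\Bigl(\frac1{\log R}\Bigr)+O\bigl(R^{-1/14}\bigr).\qedhere
\]
\end{proof}

\begin{rema}
A trajectory through $\eps$ that leaves $[-R,R]^2$ has more than $R$ edges, and one that stays in this square has $O(R^2)$ edges. So, at density $8/9$, the probability that $\gamma$ has more than $k$ edges is also of order $1/\log k$.
\end{rema}

\section{Open questions}\label{sec:open}

We have not settled the localization problem for any density in $(0,1)$ other than $8/9$. Proposition \ref{prop:compare} holds for all of them, and reduces the problem to a statement about a single trajectory: the density of $\Gamma$ should become arbitrarily small along some sequence of odd circumferences. Our proof of this statement uses the exchange relation \eqref{eq:exch}, which is available only on the curve \eqref{eq:curve}.

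On that curve, two refinements are missing. Lemma \ref{lemm:even} uses the symmetry $a=b$, so we have no rate of decay of $\theta(R)$ when $a\ne b$. And at density $8/9$, we do not know whether $\theta(R)\log R$ converges.

Finally, let $d_\alpha$ be the degree of the component of the Brauer loop scheme indexed by the link pattern $\alpha$. These integers have sum $B_L$ \cite{KZJ}, and Theorem \ref{theo:form} can be written
\[
\sum_{\langle\alpha,\beta\rangle=1}d_\alpha\,d_\beta=B_{L-1}\,B_{L+1}.
\]
Aval and Duchon \cite{AD} ask for a bijection behind the product formulas for quarter-turn symmetric ASM's. In the same spirit, is there a geometric or combinatorial explanation of this identity?

\begin{thebibliography}{99}

\bibitem{AD}
{\sc J.-C. Aval, P. Duchon},
{\em Enumeration of alternating sign matrices of even size (quasi-)invariant under a quarter-turn rotation},
Electron. J. Combin. {\bf 17} (2010), R51.

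\bibitem{BT}
{\sc L. A. Bunimovich, S. E. Troubetzkoy},
{\em Recurrence properties of Lorentz lattice gas cellular automata},
J. Stat. Phys. {\bf 67} (1992), 289--302.

\bibitem{CS}
{\sc L. Cantini, A. Sportiello},
{\em Proof of the Razumov-Stroganov conjecture},
J. Combin. Theory Ser. A {\bf 118} (2011), 1549--1574.

\bibitem{DFZJ}
{\sc P. Di Francesco, P. Zinn-Justin},
{\em Inhomogeneous model of crossing loops and multidegrees of some algebraic varieties},
Comm. Math. Phys. {\bf 262} (2006), 459--487.

\bibitem{dGN}
{\sc J. de Gier, B. Nienhuis},
{\em Brauer loops and the commuting variety},
J. Stat. Mech. (2005), P01006.

\bibitem{Gri}
{\sc G. Grimmett},
{\em Percolation}, second edition, Springer, 1999.

\bibitem{IP}
{\sc Y. Ikhlef, A. Ponsaing},
{\em Finite-size left-passage probability in percolation},
J. Stat. Phys. {\bf 149} (2012), 10--36.

\bibitem{JRS}
{\sc J. L. Jacobsen, N. Read, H. Saleur},
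{\em Dense loops, supersymmetry, and Goldstone phases in two dimensions},
Phys. Rev. Lett. {\bf 90} (2003), 090601.

\bibitem{KZJ}
{\sc A. Knutson, P. Zinn-Justin},
{\em A scheme related to the Brauer loop model},
Adv. Math. {\bf 214} (2007), 40--77.

\bibitem{KS}
{\sc G. Kozma, V. Sidoravicius},
{\em Lower bound for the escape probability in the Lorentz mirror model on $\Z^2$},
Israel J. Math. {\bf 209} (2015), 683--685.

\bibitem{Kup}
{\sc G. Kuperberg},
{\em Symmetry classes of alternating-sign matrices under one roof},
Ann. of Math. {\bf 156} (2002), 835--866.

\bibitem{Law}
{\sc G. F. Lawler},
{\em A self-avoiding random walk},
Duke Math. J. {\bf 47} (1980), 655--693.

\bibitem{Li}
{\sc L. Li},
{\em Polynomial bound for the localization length of Lorentz mirror model on the 1D cylinder},
{\tt arXiv:2010.05900}.

\bibitem{MNR}
{\sc M. J. Martins, B. Nienhuis, R. Rietman},
{\em Intersecting loop model as a solvable super spin chain},
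Phys. Rev. Lett. {\bf 81} (1998), 504--507.

\bibitem{MN}
{\sc S. Mitra, B. Nienhuis},
{\em Exact conjectured expressions for correlations in the dense $O(1)$ loop model on cylinders},
{\tt arXiv:cond-mat/0407578}.

\bibitem{NSSO}
{\sc A. Nahum, P. Serna, A. M. Somoza, M. Ortu\~no},
{\em Loop models with crossings},
Phys. Rev. B {\bf 87} (2013), 184204.

\bibitem{NT}
{\sc P. Nevai, V. Totik},
{\em Weighted polynomial inequalities},
Constr. Approx. {\bf 2} (1986), 113--127.

\bibitem{RS}
{\sc A. V. Razumov, Y. G. Stroganov},
{\em Combinatorial nature of the ground-state vector of the $O(1)$ loop model},
Theoret. and Math. Phys. {\bf 138} (2004), 333--337.

\bibitem{RC}
{\sc T. W. Ruijgrok, E. G. D. Cohen},
{\em Deterministic lattice gas models},
Phys. Lett. A {\bf 133} (1988), 415--418.

\bibitem{Zhou}
{\sc W. Zhou},
{\em An exact strip observable and the half-plane one-arm probability for critical bond percolation on the square lattice},
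{\tt arXiv:2609.18421}.

\bibitem{ZKC}
{\sc R. M. Ziff, X. P. Kong, E. G. D. Cohen},
{\em Lorentz lattice-gas and kinetic-walk model},
Phys. Rev. A {\bf 44} (1991), 2410--2428.

\end{thebibliography}
\end{document}
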